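\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\pim}{\pi_1M}
\newcommand{\slt}{\mathfrak{sl}_2\C}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\PNP}{\mathsf{P}^{\mathsf{NP}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ad}{Ad}

\title{Recognizing and comparing closed hyperbolic 3--manifolds\\
in polynomial time with an NP oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
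\maketitle

\begin{abstract}
We show that a polynomial time algorithm with an $\NP$ oracle can decide whether
a triangulated closed orientable $3$--manifold is hyperbolic, compute its
holonomy and volume if it is, and decide whether it is homeomorphic to a second
given manifold. In particular these problems can be solved in polynomial space
and in singly exponential time. The previous bound for the homeomorphism problem
was triply exponential.
\end{abstract}

\section{Introduction}\label{sec:intro}

Our $3$--manifolds are connected and orientable. The letter $t$ denotes a bound
for the number of tetrahedra in the input, and the constants implied by
$O(\cdot)$ and $\poly(\cdot)$ are universal. Two definitions are needed to state
the results.

\begin{definition}
An \emph{oracle algorithm} is a deterministic algorithm which runs in polynomial
time and may ask, at unit cost, whether strings belong to a fixed language in
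$\NP$. The decision problems solved by oracle algorithms form the class $\PNP$.
\end{definition}

\begin{remark}\label{rem:oracle}
An oracle algorithm can find a witness to a true $\NP$ statement, one bit at a
time. If its questions are answered by exhaustive search, it becomes an ordinary
algorithm using space $\poly(t)$ and time $2^{\poly(t)}$.
\end{remark}

\begin{definition}
Let $M$ be a triangulated closed hyperbolic $3$--manifold. A \emph{description of
the hyperbolic structure to precision $n$} consists of rational approximations,
with error at most $2^{-n}$, to the volume of $M$ and to matrices generating a
Kleinian group $\Gamma$ with $\Hy/\Gamma\cong M$, together with an isomorphism
$\pim\to\Gamma$. The isomorphism is given by a straight-line program
(Section~\ref{sec:tools}) for the image of each edge generator of $\pim$.
\end{definition}

Manning \cite{Man}, following an idea of Casson, gave an algorithm which decides
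whether a closed $3$--manifold is hyperbolic and finds the structure, provided
that a solution to the word problem is supplied. It comes with no bound on the
running time. We prove the following, with the triangulation as the only
topological input.

\medskip\noindent
{\bf Theorem \ref{th:main}}\quad{\sl There is an oracle algorithm which, given a
triangulated closed $3$--manifold $M$ and an integer $n$ in unary, decides whether
or not $M$ is hyperbolic, and if so describes the hyperbolic structure to
precision $n$.}

\medskip\noindent
{\bf Theorem \ref{th:homeo}}\quad{\sl There is an oracle algorithm which, given two
triangulated closed $3$--manifolds, at least one of them hyperbolic, decides
whether or not they are homeomorphic.}

\medskip
For manifolds already known to be geometric, hyperbolicity has a short
certificate.

\medskip\noindent
{\bf Theorem \ref{th:np}}\quad{\sl Some language in $\NP$ contains every
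triangulation of a closed hyperbolic $3$--manifold, and no triangulation of a
closed $3$--manifold with zero simplicial volume.}

\subsection{Context}

Geometrization removes the hypothesis on the word problem from Manning's theorem.
Scott and Short \cite{SS} used his algorithm to compare two hyperbolic manifolds.
Kuperberg \cite{Kup} showed that geometric structures can be found, and closed
$3$--manifolds compared, in time bounded by a tower of exponentials of fixed
height. Scull \cite{Scu} finds and compares the hyperbolic structures on two
closed hyperbolic $3$--manifolds in time
\[ 2^{2^{t^{O(t)}}}. \]
These are the best earlier bounds known to us. Theorems \ref{th:main} and
\ref{th:homeo} lower the time to $2^{\poly(t)}$, and put both decision problems in
the second level of the polynomial hierarchy.

More is known for manifolds with boundary. Haraway and Hoffman \cite{HH} showed
that hyperbolicity of irreducible cusped manifolds is in $\coNP$. Baldwin and
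Sivek \cite{BS} survey the present position, including announced work of Baroni
and Lackenby which puts hyperbolicity of knots in $\NP$. In the closed case one
must also exclude the small Seifert fibered spaces, which need not contain an
essential surface. Theorem \ref{th:np} does this.

We do not show that either of our two decision problems is in $\NP$ or in $\coNP$,
and we compute the holonomy without constructing a homeomorphism
$M\to\Hy/\Gamma$. Removing the oracle from either theorem would give a polynomial
time test for the $3$--sphere, by connected sum with a fixed hyperbolic manifold.

Several ideas in the proof are borrowed. Searching among representations of
$\pim$ is the approach of Casson and Manning. That the holonomy is singled out by
its volume is due to Gromov, Thurston and Goldman (see \cite{Dun}), and was applied
to triangulations by Luo, Tillmann and Yang \cite{LTY}. We make it quantitative
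with the barycenter map of Besson, Courtois and Gallot \cite{BCG}; related gap
theorems appear in \cite{BBCG}. Triangulating the thick part goes back to
J{\o}rgensen and Thurston \cite{Thu}. Correcting an approximate representation by
means of vanishing cohomology is the method of \cite{Kaz,DGLT}, and Goerner
\cite{Goe} handles redundant equations in verified computations on closed
manifolds. Our compression argument adapts that of Plandowski and Rytter
\cite{PR} for word equations. The words to which we apply it play the role of the
canonical representatives of Rips and Sela \cite{RS}. Compressed words in a fixed
hyperbolic group are studied in \cite{HLS}; here the group varies with the input.

\subsection{Outline}

We use Perelman's theorem in the following form. \emph{Atoroidal} means
containing no embedded incompressible torus.

\begin{theorem}[see \cite{MT}]\label{th:geom}
A closed irreducible atoroidal $3$--manifold is hyperbolic or Seifert fibered.
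\end{theorem}

Known results on normal surfaces take care of the hypotheses.

\begin{lemma}\label{lem:normal}
There is an oracle algorithm which, given a triangulated closed $3$--manifold $M$,
correctly reports either that $M$ is not hyperbolic, or that $M$ is irreducible
and atoroidal.
\end{lemma}

\begin{proof}
If a triangulation has a normal sphere other than a vertex link, then it has one
with coordinates at most $2^{O(t)}$ \cite{JR,HLP}. Such a sphere can be recognized
in polynomial time \cite{AHT}, so the oracle finds one. Crushing it takes
polynomial time and lowers the number of tetrahedra. The topological effect is to
undo connected sums and to delete copies of $S^3$, $\mathbb{RP}^3$, $L(3,1)$ and
$S^2\times S^1$ \cite{JR,Bur}. After at most $t$ crushings we have
$M\cong M_0\#M_1\#\cdots\#M_r$, where $M_0$ is a sum of manifolds from this list.
The other $M_i$ are given by triangulations whose only normal spheres are vertex
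links, so they are irreducible.

Comparing $H_1(M)$ with $\bigoplus_{i\ge1}H_1(M_i)$ tells us whether $M_0=S^3$. The
oracle tells us which other $M_i$ are $S^3$, as sphere recognition is in $\NP$
\cite{Iva,Sch2}. Unless $M_0=S^3$ and exactly one $M_i$ is not $S^3$, the manifold
$M$ is not hyperbolic. In the remaining case $M$ is irreducible. Among closed
irreducible manifolds, being toroidal is in $\NP$ \cite[Theorem 4]{HH}, so one
more question finishes the test.
\end{proof}

It remains to certify that $\pim$ has a representation of a given volume. The
obstacle is size. The given generators of $\pim$ may move a base point an
exponential distance, and then their matrices have exponentially many digits. We
therefore pass through a second presentation, which is adapted to the geometry.

Section \ref{sec:tools} collects tools. Section \ref{sec:gap} shows that $O(t)$
digits of the volume distinguish the holonomy from all other representations.
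Section \ref{sec:model} builds the second presentation, and Section
\ref{sec:newton} certifies a representation of it. Section \ref{sec:compress}
shows that an isomorphism from the first presentation to the second can be written
down, and checked to be a homomorphism, in polynomial time. Section
\ref{sec:main} assembles the certificate and proves the theorems.

\section{Long words, volume and size}\label{sec:tools}

After two barycentric subdivisions, the triangulation $T$ of $M$ is simplicial.
Orient $M$, order the vertices and choose a spanning tree. Each edge $e$ gives an
\emph{edge generator} $g_e\in\pim$. The relations are $g_e=1$ for edges of the
tree, and $g_{01}g_{12}=g_{02}$ for each triangle with vertices $0<1<2$.

Let $o\in\Hy$ be the point fixed by $SU(2)$. The \emph{displacement} of
$g\in SL_2\C$ is
\[ |g|=d(o,go)=2\log\|g\|, \]
where $\|g\|$ is the operator norm. If $M$ is hyperbolic we write $M=\Hy/\Gamma$,
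preserving orientation, and lift $\Gamma$ to $SL_2\C$ \cite{CS}. For a word $V$ in
generators of $\Gamma$, the symbol $|V|$ always means the displacement of the
element it represents. A \emph{factor} of a word is a block of consecutive
letters. Words need not be reduced.

\subsection{Computing with long words}

A \emph{straight-line program} is a list of words, each defined as a letter, the
inverse of a letter, the empty word, or the concatenation of two earlier words. It
represents the last word in the list. We need two facts, both found in
\cite{Loh,Sch1}.
\begin{enumerate}
\item[(W1)] (Lohrey) One can decide in polynomial time whether two straight-line
programs represent the same element of a free group.
\item[(W2)] (Hagenah) A program which may also take specified factors of earlier
words can be converted to a straight-line program of polynomially related size.
\end{enumerate}
In (W1) the rank may be part of the input, since one can embed in the free group
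of rank two. In (W2) we may allow inverses of earlier words, at the cost of
doubling the list.

By \emph{interval arithmetic at precision $b$} we mean computation with floating
point numbers having $b$--bit mantissas, exponents written in binary, and rigorous
error bounds. Evaluating a straight-line program on matrices in this way takes
polynomial time, since the exponents have polynomially many bits. The error
bounds are always valid, although cancellation may make them large.

\subsection{The volume of a representation}

Let $N$ be a closed oriented $3$--manifold and $\rho\colon\pi_1N\to SL_2\C$ a
representation. Its volume $\vol(\rho)$ is the integral over $N$ of the pullback of
the volume form by any smooth equivariant map $\widetilde N\to\Hy$. We recall some
standard properties \cite{Thu,Dun,NY}. The volume is the value on $\rho_*[N]$ of a
cohomology class of the abstract group $PSL_2\C$. So it adds under connected sum,
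and is multiplied by the degree when $\rho$ is pulled back by a map. Its absolute
value is at most a constant times the simplicial volume of $N$, which vanishes
when $N$ is Seifert fibered.

Suppose that $N$ is triangulated as above. Assign a nonzero vector $v_i\in\C^2$ to
each vertex, and put $c_{ij}=\det(v_i,\rho(g_{ij})v_j)$ for each edge. Then
\begin{equation}\label{eq:vol}
\vol(\rho)=\sum_{\text{tetrahedra}}\pm\,
\mathcal D\Bigl(\frac{c_{02}c_{13}}{c_{03}c_{12}}\Bigr).
\end{equation}
Here $\mathcal D$ is the Bloch--Wigner dilogarithm, the sign compares the order of
the vertices with the orientation, and a tetrahedron with some $c_{ij}=0$
contributes zero. The function $\mathcal D$ is H\"older continuous on the Riemann
sphere, and can be evaluated to $b$ bits in time $\poly(b)$.

\subsection{Bounds from the triangulation}

Write $\sys M$ for the length of a shortest closed geodesic.

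\begin{lemma}\label{lem:size}
If $M=\Hy/\Gamma$, then $\vol M=O(t)$, $\diam M=O(t)$ and $\sys M\ge2^{-O(t)}$.
Every isomorphism $\pim\to\Gamma$ is conjugate in $\Gamma$ to an isomorphism $f$
with $\sum_e|f(g_e)|\le2^{O(t)}$.
\end{lemma}

\begin{proof}
The volume bound follows from \eqref{eq:vol}. White \cite{Whi} and Agol and Liu
\cite[Theorem 9.1]{AL} bound the diameter by a constant times the length of any
presentation of $\pim$. A short geodesic of length $\ell$ has an embedded tube of
radius at least $\frac12\log(1/\ell)-O(1)$ \cite{Mey}. This radius is at most
$\diam M$, which gives the bound on $\sys M$.

The set $\mathrm{Hom}(\pim,SL_2\C)$ is defined by $O(t)$ quadratic equations with
bounded integer coefficients in $O(t)$ real variables. Every component of such a
set meets the ball of radius $2^{2^{O(t)}}$ about the origin \cite{BR}. The
$SL_2\C$--conjugacy class of the given isomorphism is a component: it is
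connected, it is closed by irreducibility, and it is open by local rigidity
\cite{Wei}. So the images of the $g_e$ move some point of $\Hy$ by at most
$2^{O(t)}$. An element of $\Gamma$ carries this point to within $\diam M$ of $o$.
\end{proof}

\section{Separating the holonomy from other representations}\label{sec:gap}

\begin{theorem}\label{th:gap}
There is a universal $c>0$ with the following property. Let $M=\Hy/\Gamma$ be
closed and let $\rho\colon\Gamma\to SL_2\C$. Then $\vol(\rho)\le\vol M$. If
\[ \vol(\rho)>\vol M-c\min(1,\sys M), \]
then there is a $\rho$--equivariant diffeomorphism $\Hy\to\Hy$ preserving
orientation. In that case $\rho$ is discrete and faithful in $PSL_2\C$, its
quotient is homeomorphic to $M$, and $\vol(\rho)=\vol M$.
\end{theorem}

\begin{proof}
Choose a continuous $\rho$--equivariant map $\varphi\colon\Hy\to\Hy$, and choose
$s>2$ with $\beta=(s/2)^3\le1.05$. Let $m_x$ be the probability measure on $\Hy$
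with density proportional to $(\cosh d(x,z))^{-s}$. The normalizing constant does
not depend on $x$. Let $\nu_y$ be the visual probability measure seen from $y$, and
put $\mu_x=\int\nu_{\varphi(z)}\,dm_x(z)$.

Let $B_\theta$ be the Busemann function of $\theta\in\partial\Hy$ which vanishes at
$o$. Its Hessian is $I-dB_\theta\otimes dB_\theta$. As $\mu_x$ is absolutely
continuous, $\int B_\theta\,d\mu_x(\theta)$ is a proper function with positive
definite Hessian. Let $F(x)$ be its minimum point. The map $F$ is equivariant, and
it is smooth by the implicit function theorem applied to
\begin{equation}\label{eq:bary}
\int (dB_\theta)_{F(x)}\,d\mu_x(\theta)=0.
\end{equation}
Let $H=\int dB_\theta\otimes dB_\theta\,d\mu_x$, evaluated at $F(x)$. It is positive
definite with trace $1$. For $u\in T_x\Hy$, rotational symmetry gives
$\int(\partial_ud(x,z))^2\,dm_x(z)=\|u\|^2/3$. Differentiating \eqref{eq:bary} and
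using the Cauchy--Schwarz inequality, we get
\[ \bigl|\langle(I-H)\,dF(u),w\rangle\bigr|\le
\frac{s}{\sqrt3}\,\langle Hw,w\rangle^{1/2}\,\|u\|. \]
Let $e_2,e_3$ be the elementary symmetric functions of the eigenvalues $\lambda_i$
of $H$, and put $q=e_3/e_2=(\sum\lambda_i^{-1})^{-1}$. We have $\det(I-H)=e_2-e_3$
and $e_2^2\ge3e_3$. So the Jacobian $J$ of $F$ satisfies
\[ |J|\le\Bigl(\frac s{\sqrt3}\Bigr)^3\frac{\sqrt{e_3}}{e_2-e_3}
\le\frac{8\beta}{9(1-q)}. \]
Since $q\le1/9$, this gives $J\le\beta$. Letting $s\to2$ proves the first
assertion.

Where $J\ge0.95$, the same inequality gives $\min\lambda_i\ge q\ge1/100$, and so
$\|(I-H)^{-1}\|\le50$. The covariant derivatives of $B_\theta$ of orders one to
three are bounded. The first two derivatives in $x$ of the density of $m_x$ are
bounded by a constant times that density. Differentiating \eqref{eq:bary} twice
therefore shows that $dF$, $\nabla dF$ and $dJ$ are bounded on $\{J\ge0.95\}$, by a
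constant independent of $M$, $\rho$ and $s$.

Suppose that $J\le0.97$ somewhere. Then either this holds everywhere, or $J=0.97$
at some point. In both cases $J\le0.98$ on a ball in $\Hy$ of universal radius
$r$, and we may take $2r$ smaller than the Margulis constant. By the Margulis
lemma this ball meets each orbit in at most $1+4r/\sys M$ points. Hence
\[ \beta\vol M-\vol(\rho)=\int_M(\beta-J)\ge c\min(1,\sys M) \]
for a universal $c>0$. For $s$ close to $2$ this contradicts the hypothesis.

For such $s$, then, $J>0.97$ and $dF$ is bounded everywhere. So $(dF)^{-1}$ is
bounded too. It follows that $F$ is a covering map, and hence a diffeomorphism.
\end{proof}

\section{A presentation adapted to the geometry}\label{sec:model}

We record the thin parts by their Dehn filling coefficients, written in binary.

\begin{definition}\label{def:model}
A \emph{model} consists of:
\begin{enumerate}
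\item a compact oriented simplicial $3$--manifold $N_0$ with ordered vertices,
whose boundary is a possibly empty union of tori $\partial_j$;
\item a spanning tree of $N_0$ which meets each $\partial_j$ in a spanning tree;
\item an integral $1$--cocycle $k$ on $\partial N_0$ which vanishes on the tree, and
whose values on each $\partial_j$ have greatest common divisor $1$.
\end{enumerate}
Its \emph{filling} $N$ is obtained by Dehn filling each $\partial_j$ along the
kernel of $k\colon H_1(\partial_j)\to\Z$.
\end{definition}

These conditions can be checked in polynomial time. Let the alphabet $A$ consist of
the edges lying neither in the tree nor in $\partial N_0$, and one letter $\tau_j$
for each torus. For an edge $e$, let $x_e$ be the word $\tau_j^{k(e)}$ if
$e\subset\partial_j$, the empty word if $e$ is in the tree, and the letter $e$
otherwise. For a triangle $\sigma$ put $r_\sigma=x_{01}x_{12}x_{02}^{-1}$. This is
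freely trivial when $\sigma\subset\partial N_0$. Call the other triangles
\emph{interior}. By van Kampen's theorem,
\[ G=\langle A\mid r_\sigma,\ \sigma\text{ interior}\rangle \]
is $\pi_1N$. Counting simplices and using $\chi(N_0)=\chi(\partial N_0)=0$ gives
\begin{equation}\label{eq:euler}
\#A-\#\{\text{interior triangles}\}+\#\{\text{tetrahedra}\}=1.
\end{equation}

Now suppose that $M=\Hy/\Gamma$. Take the Margulis tubes about all sufficiently
short geodesics, and decrease their radii by $3$. This gives open tubes $\Theta_j$
of radius at least $1$, with cores of length $\ell_j\le1$, whose
$3$--neighborhoods are disjoint embedded tubes. Outside the $\Theta_j$ the
injectivity radius exceeds $10\epsilon$, for a universal $\epsilon<1/100$. Fix a
maximal $\epsilon$--separated set $q_1,\dots,q_m$ in $M\setminus\bigcup\Theta_j$. By
Lemma \ref{lem:size}, $m=O(t)$. Conjugate $\Gamma$ so that $o$ lies over $q_1$. Then
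at most $2^{O(R)}$ elements of $\Gamma$ have displacement at most $R$, for $R\ge1$.

\begin{lemma}\label{lem:model}
$M$ is the filling of a model with $O(t)$ simplices, with the following properties.
\begin{enumerate}
\item $N_0$ is the closure of the complement of solid tori $\Pi_j\supset\Theta_j$
whose lifts to $\Hy$ are convex, and $\partial N_0$ is a full subcomplex.
\item The simplices are geodesic, of diameter at most $2\epsilon$, and each unit
ball in $\Hy$ meets $O(1)$ of their lifts.
\item Under the identification $G=\Gamma$, all letters of $A$ and all words $x_e$
have displacement $O(t)$. The axis of $\tau_j$ lies within $O(t)$ of $o$, and
$|k(e)|\le2^{O(t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The principal curvatures of $\partial\Theta_j$ lie between $\tanh1$ and $\coth1$.
Choose a net in $\partial\Theta_j$ with small universal spacing. For a lift
$\widetilde\Theta$ of $\Theta_j$, let $\widetilde\Pi$ be the intersection of its
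supporting half-spaces at the lifted net points. If the spacing is small enough,
$\widetilde\Pi$ lies in the $1$--neighborhood of $\widetilde\Theta$. It is convex
and contains the axis in its interior, so its quotient $\Pi_j$ is a solid torus.

Let $R\ge1$ be the radius of $\widetilde\Theta$. A point of a supporting plane at
distance $s$ from the point of tangency has distance $r$ from the axis, where
$\sinh r\ge\sinh R\cosh s$. So the plane meets the $2$--neighborhood of
$\widetilde\Theta$ only for bounded $s$. Thus $O(1)$ of the planes meet any ball of
radius $2\epsilon$ in that neighborhood.

Consider the Voronoi decomposition of $\Hy$ given by the lifts $\tilde q$ of the
$q_i$. The part of the cell of $\tilde q$ lying over $N_0$ is within $\epsilon$ of
$\tilde q$. At most one $\widetilde\Pi$ meets $B(\tilde q,2\epsilon)$. Cut the cell
along those of its planes which meet this ball, and discard what lies in
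$\widetilde\Pi$. This tiles $N_0$ by $O(t)$ convex polyhedra of diameter at most
$2\epsilon$. Each has $O(1)$ faces, and $O(1)$ of their lifts meet any unit ball.
Subdivide their faces and edges along their mutual intersections, and take a
geodesic barycentric subdivision of the resulting cell complex. This gives (1)
and (2).

Choose a tree as in Definition \ref{def:model}, and a lift of it within $O(t)$ of
$o$. Give a lifted vertex $v$ the label $\lambda(v)=\gamma$ if it lies in the
$\gamma$--translate of this lift. Then $d(v,\lambda(v)o)=O(t)$. Let
$\widetilde\Pi_j\supset\widetilde\Theta_j$ be the lift of $\Pi_j$ which meets the
lifted tree, and let $\tau_j$ generate its stabilizer. Its axis is within $O(t)$ of
$o$, by the diameter bound. The vertices of $\partial\widetilde\Pi_j$ have labels in
$\langle\tau_j\rangle$. The rule $x_e=\lambda(v)^{-1}\lambda(v')$, for a lift
$[v,v']$ of $e$, now defines both $k$ and the identification $G=\Gamma$. Finally,
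$|k(e)|\ell_j\le|x_e|=O(t)$ and $\ell_j\ge2^{-O(t)}$.
\end{proof}

We fix this \emph{geometric model}. It depends only on $\Gamma$, and not on $T$. A
\emph{syllable} is a letter of $A^{\pm1}$, or a power $\tau_j^k$ with
$|k|\ell_j\le1$. The \emph{weight} of a word is the least number of syllables into
which it can be cut. A word of weight $L$ has a straight-line program with $O(tL)$
lines, and all its factors have displacement $O(tL)$. The word $\tau_j^k$ has weight
at most $1+2|k|\ell_j\le1+2|\tau_j^k|$.

\begin{lemma}\label{lem:area}
In the geometric model:
\begin{enumerate}
\item every $\gamma\in\Gamma$ is represented by a word $w(\gamma)$ of weight
$\poly(t,|\gamma|)$, with $w(1)$ empty and $w(\gamma^{-1})=w(\gamma)^{-1}$;
\item a word of weight $L$ which is trivial in $G$ is freely equal to a product of
$\poly(t,L)$ conjugates of the $r_\sigma^{\pm1}$, by words of weight $\poly(t,L)$.
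\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge the lifted triangulation of $N_0$ to an abstract simplicial complex
$\mathcal K$, by letting every finite set of vertices on one lifted $\Pi_j$ span a
simplex. Label an old edge by its word $x_e$, and a new edge $[v,v']$ by the power
of $\tau_j$ equal to $\lambda(v)^{-1}\lambda(v')$. The label of $[v,v']$ has weight
$O(t+d(v,v'))$. The boundary of a triangle of $\mathcal K$ reads either a freely
trivial word or a cyclic permutation of some $r_\sigma^{\pm1}$.

Send each point of $\Hy$ to a vertex of $\mathcal K$ as follows. A point over $N_0$
goes to a vertex of the smallest simplex containing it. A point inside a lifted
$\Pi_j$ goes to a vertex of its boundary at distance $O(t)$. Points of one closed
simplex, or of one closed lifted $\Pi_j$, then go to vertices of that simplex or
tube.

For (1), take a vertex $v$ with label $1$. The simplices and tubes cut the segment
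$[v,\gamma v]$ into $O(t+|\gamma|)$ intervals. Their endpoints give an edge path in
$\mathcal K$ whose label represents $\gamma$. The choices can be made symmetric
under inversion because $\Gamma$ is torsion-free.

For (2), spell the word by a loop of $O(tL)$ edges of $\mathcal K$, using one edge
for each syllable and joining these by paths in lifts of the tree. Realize the
edges as geodesic segments, each of length $O(t)$, and cone the loop to a generic
point near $o$. The resulting disc is covered by $\poly(t,L)$ unit balls. So the
tetrahedra and the convex tubes cut its triangles into convex polygons having
$\poly(t,L)$ sides in all. Triangulate these polygons. The assignment above maps
the triangulated disc simplicially to $\mathcal K$. Each edge of the original loop
is replaced by a path in the same edge or on the same tube, with a freely equal
label. We have a van Kampen diagram with $\poly(t,L)$ cells whose edge labels have
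weight $\poly(t,L)$, and (2) follows.
\end{proof}

\section{Certifying a representation}\label{sec:newton}

The equations $r_\sigma=I$ are redundant, so the inverse function theorem does not
apply to them directly. The redundancy comes from the tetrahedra. For each of
them we have, in the free group $F(A)$,
\begin{equation}\label{eq:identity}
r_{012}\,r_{023}=x_{01}\,r_{123}\,x_{01}^{-1}\,r_{013}.
\end{equation}

Fix any model. Let $C^1,C^2,C^3$ be the spaces of $\slt$--valued functions on $A$,
on the interior triangles and on the tetrahedra, with their Euclidean norms. Given
matrices $X_a\in SL_2\C$ for $a\in A$, and $u\in C^1$, define
$\rho_u\colon F(A)\to SL_2\C$ by $\rho_u(a)=\exp(u_a)X_a$. Let $\Phi(u)\in C^2$
consist of the traceless parts of the matrices $\rho_u(r_\sigma)$. Let
$d^1\colon C^1\to C^2$ be the derivative of $\Phi$ at $0$, and define
$d^2\colon C^2\to C^3$ by
\[ (d^2y)_{0123}=y_{012}+y_{023}-\Ad(\rho_0(x_{01}))\,y_{123}-y_{013}, \]
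where $y=0$ on boundary triangles.

\begin{definition}
A \emph{seed} consists of matrices $X_a\in SL_2\Q(i)$, linear maps
$h\colon C^2\to C^1$ and $h'\colon C^3\to C^2$ defined over $\Q(i)$, and an integer
$Q$ larger than the number of simplices of $N_0$, such that:
\begin{enumerate}
\item[(S1)] $\|\rho_u(x_e)\|\le Q$ for all edges $e$, whenever $\|u\|\le1/Q$;
\item[(S2)] $\|\rho_0(r_\sigma)-I\|\le Q^{-K}$ for all $\sigma$;
\item[(S3)] $\|h\|,\|h'\|\le Q$ and $\|d^1h+h'd^2-\mathrm{id}\|\le1/4$.
\end{enumerate}
Here $K$ is a universal constant, chosen in the next proof.
\end{definition}

\begin{lemma}\label{lem:newton}
A seed determines a vector $u$ with $\|u\|\le2Q\|\Phi(0)\|$ for which $\rho=\rho_u$
is a representation of $G$. The space of cocycles $Z^1(G,\Ad\rho)$ has complex
dimension at most $3$.
\end{lemma}

\begin{proof}
Write $\theta$ for any quantity of the form $Q^{O(1)-K/2}$, where the implied
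constant is independent of $K$. By (S1) and Cauchy's estimates, the first two
derivatives of $\rho_u(x_e)^{\pm1}$ and of $\rho_u(r_\sigma)$ are at most $Q^{O(1)}$
for $\|u\|\le1/(2Q)$.

Suppose that $\|u\|\le Q^{-K/2}$. Each $\rho_u(r_\sigma)$ is within $\theta$ of $I$
and has determinant $1$, so it equals $I+\Phi(u)_\sigma+O(\|\Phi(u)\|^2)$.
Substituting this in \eqref{eq:identity} gives
$\|d^2\Phi(u)\|\le\theta\|\Phi(u)\|$. By Taylor's theorem and (S3),
\[ \|\Phi(u-h\Phi(u))\|\le\|\Phi(u)-d^1h\Phi(u)\|+\theta\|\Phi(u)\|
\le(\tfrac14+\theta)\|\Phi(u)\|. \]
For large $K$, the iteration $u\mapsto u-h\Phi(u)$ starting at $0$ therefore at least
halves $\|\Phi\|$ at each step, and stays within $2Q\|\Phi(0)\|\le Q^{-K/2}$ of $0$.
At its limit $u$, all relators are sent to $I$.

The kernel of $d\Phi_u$ is isomorphic to $Z^1(G,\Ad\rho)$. The map
$d\Phi_u\,h+h'd^2$ is within $1/2$ of the identity, so $d\Phi_u$ has rank at least
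$\dim C^2-\dim C^3$. By \eqref{eq:euler} this number is $\dim C^1-3$.
\end{proof}

To find a small seed for the geometric model we use infinitesimal rigidity in its
uniform version. Give the flat bundle $\Hy\times_\Gamma\slt$ its usual metric, in
which the norm of $X$ at $go$ is $\|\Ad(g^{-1})X\|$. The Bochner formula of
Matsushima and Murakami \cite{MM} (see \cite[Lemma 4.1]{BV}) gives a constant $C$,
independent of the closed manifold $M$, such that every $1$--form with values in
this bundle satisfies
\begin{equation}\label{eq:bochner}
\|\omega\|_{L^2}\le C\bigl(\|d\omega\|_{L^2}+\|d^*\omega\|_{L^2}\bigr).
\end{equation}

\begin{lemma}\label{lem:exact}
In the geometric model, let $X_a$ be the matrix of $a\in\Gamma$. Then
$d^1h+h'd^2=\mathrm{id}$ for some linear maps $h,h'$ of norm at most $2^{\poly(t)}$.
\end{lemma}

\begin{proof}
Write $\lesssim$ for inequality up to a factor $2^{\poly(t)}$, and $\gamma\cdot X$ for
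$\Ad(\gamma)X$. Let $D=O(t)$ be larger than $1$, than $\diam M$, and than the
displacement of every letter.

\emph{Step 1: every $u\in C^1$ is at distance $\lesssim\|d^1u\|$ from a coboundary
$a\mapsto X-a\cdot X$.} Put $\eta=\|d^1u\|$. Extend $u$ to $F(A)$ by the rule
$u(xy)=u(x)+x\cdot u(y)$, so that $(d^1u)_\sigma=u(r_\sigma)$. For $|\gamma|\le10D$ put
$u(\gamma)=u(w(\gamma))$. Lemma \ref{lem:area} gives
\begin{equation}\label{eq:almost}
\|u(\gamma\gamma')-u(\gamma)-\gamma\cdot u(\gamma')\|\lesssim\eta
\qquad\text{and}\qquad \|u(w(a))-u_a\|\lesssim\eta
\end{equation}
whenever the terms are defined.

By normalizing a cutoff function, choose $\psi\ge0$ supported in $B(o,2D)$, with
$\sum_\gamma\psi(\gamma^{-1}x)=1$ and $\|\psi\|_{C^2}\lesssim1$. On $B(o,8D)$ define
$S(x)=\sum_\gamma\psi(\gamma^{-1}x)u(\gamma)$, and put
$S_\gamma(x)=\gamma\cdot S(\gamma^{-1}x)$. There are $2^{O(t)}$ terms in the sum, so
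\eqref{eq:almost} gives
\begin{equation}\label{eq:S}
\|S-S_\gamma-u(\gamma)\|_{C^2(B(o,3D))}\lesssim\eta\qquad\text{for }|\gamma|\le5D.
\end{equation}
The form $\omega=\sum_\gamma\psi(\gamma^{-1}x)\,dS_\gamma$ is equivariant. By
\eqref{eq:S}, the $C^1$ norm of $\omega-dS$ on $B(o,3D)$ is $\lesssim\eta$. This ball
covers $M$, with multiplicity $2^{O(t)}$, and on it the bundle metric agrees with
the constant one up to a factor $2^{O(t)}$. Hence $\|d\omega\|_{L^2}\lesssim\eta$.

The Hodge decomposition gives an equivariant function $S'$ with
$d^*(\omega-dS')=0$. By \eqref{eq:bochner}, $\|\omega-dS'\|_{L^2}\lesssim\eta$. So
$d(S-S')$ has $L^2$ norm $\lesssim\eta$ on $B(o,3D)$. This ball is
$2^{O(t)}$--bilipschitz to the Euclidean unit ball. By the Poincar\'e inequality,
$S-S'$ is at $L^2$ distance $\lesssim\eta$ from a constant $X$. As $S'$ is
equivariant,
\[ S(x)-S_a(x)=(S-S')(x)-a\cdot(S-S')(a^{-1}x). \]
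Averaging over $B(o,1)$ and using \eqref{eq:S}, we get
$\|u_a-(X-a\cdot X)\|\lesssim\eta$.

\emph{Step 2: the transpose $\partial$ of $d^2$, with respect to the trace form,
satisfies $\|z\|\lesssim\|\partial z\|$.} Scale $z\in C^3$ so that its largest value
has norm $1$, and put $\eta=\|\partial z\|$. To a lift of a tetrahedron $\Delta$ whose
first vertex has label $\gamma$, assign the vector $\pm\gamma\cdot z_\Delta$, with the
sign as in \eqref{eq:vol}. The difference between the vectors on the two sides of a
triangle is, up to sign, a value of $\partial z$ translated by the label of the
triangle's first vertex.

Let $X$ be the unit vector assigned to the lift with label $1$ of a tetrahedron
where $z$ is largest. Loops of length $O(t)$ in the dual graph of $N_0$, based at
that tetrahedron, give generators $\gamma_i$ of $\Gamma$. They satisfy
$|\gamma_i|=O(t)$ and $\|\gamma_i\cdot X-X\|\lesssim\eta$. For $Y\in\slt$, the norm of
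$[Y,X]$ is a fixed multiple of the distance from $Y$ to $\C X$. So the traceless part
of each $\gamma_i$ is at distance $\lesssim\eta$ from $\C X$, and
\[ \|\gamma_i\gamma_j\gamma_i^{-1}\gamma_j^{-1}-I\|\lesssim\eta. \]
One of these commutators is nontrivial, and has displacement at least
$\sys M\ge2^{-O(t)}$. Therefore $1\lesssim\eta$.

By Step 1, $\ker d^1$ is the $3$--dimensional space of coboundaries. By Step 2, $d^2$
is onto. Differentiating \eqref{eq:identity} gives $d^2d^1=0$, and then
\eqref{eq:euler} shows that the image of $d^1$ is $\ker d^2$. The two steps also
bound the nonzero singular values of $d^1$ and $d^2$ below by $2^{-\poly(t)}$. Take
$h$ and $h'$ to be their pseudo-inverses.
\end{proof}

\begin{theorem}\label{th:seed}
For every $b$ larger than a fixed polynomial in $t$, the geometric model has a seed
of size $\poly(t,b)$ with the following properties. Interval arithmetic at
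precision $b$ verifies (S1)--(S3). The enclosure for $\rho(a)$ which it obtains from
Lemma \ref{lem:newton} lies within $2^{\poly(t)-b}$ of the matrix of $a\in\Gamma$.
\end{theorem}

\begin{proof}
Start with the data of Lemma \ref{lem:exact}, for which the left sides of (S2) and of
the last inequality in (S3) vanish. By repeated squaring, $\rho_u(x_e)$ and its
derivative are computed in $O(t)$ steps from matrices which have norm $2^{O(t)}$ at
$u=0$. Small errors in the data, and rounding errors, are thus magnified by at most
$2^{\poly(t)}$. Choose $Q=2^{\poly(t)}$ much larger than this factor and than
$\|h\|$ and $\|h'\|$. Then replace $X_a$, $h$ and $h'$ by approximations over $\Q(i)$
with error $2^{-b}$, keeping $\det X_a=1$. Both vanishing quantities, and
$2Q\|\Phi(0)\|$, now have computed bounds $2^{\poly(t)-b}$.
\end{proof}

\section{Compressing an isomorphism}\label{sec:compress}

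In this section $M=\Hy/\Gamma$, and $G=\Gamma$ is presented by the geometric model.
Let $f\colon\pim\to\Gamma$ be induced by an orientation-preserving homeomorphism.
Choose $f$, among its conjugates by elements of $\Gamma$, to minimize
$\sum_e|f(g_e)|$. By Lemma \ref{lem:size} this sum is at most $\Lambda=2^{O(t)}$. Let
$\mathcal G$ be the set of all $f(g_e)^{\pm1}$, and let $\alpha_g$ be the unit speed
geodesic from $o$ to $go$.

We first spell the elements of $\mathcal G$ so that geodesics which stay very close
together are spelled in exactly the same way.

\begin{lemma}\label{lem:code}
There are a number $E=\poly(t)$, at least the displacement of every syllable, and
words $W(g)$ representing the $g\in\mathcal G$, with the following properties.
\begin{enumerate}
\item $W(1)$ is empty and $W(g^{-1})=W(g)^{-1}$.
\item Each prefix $U$ of $W(g)$ has a parameter $s(U)\in[0,|g|]$, nondecreasing as $U$
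grows, with $d(Uo,\alpha_g(s(U)))\le E$.
\item Each factor $V$ of $W(g)$ has weight at most $\poly(t)(1+|V|)$.
\item $W(g)$ and $W(g')$ have a common prefix of displacement at least $p-E$, where
$p=\frac12(|g|+|g'|-|g^{-1}g'|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose lifts $\tilde q_i$ within $O(t)$ of $o$, in such a way that if
$B(\tilde q_i,2\epsilon)$ meets a lift of $\Theta_j$, then that lift is
$\widetilde\Theta_j$. We will choose radii $\epsilon_i\in(\epsilon,2\epsilon)$. The open
balls $\gamma B(\tilde q_i,\epsilon_i)$ cover the complement of the lifted tubes. We call
their boundaries \emph{spheres}, and give $\gamma\,\partial B(\tilde q_i,\epsilon_i)$ the
label $\gamma$. A sphere with label $\gamma$ lies within $O(t)$ of $\gamma o$, and a unit
ball meets $O(1)$ spheres.

We claim that for some $\delta=2^{-O(t)}$ the radii can be chosen so that the following
hold for all $g\in\mathcal G\setminus\{1\}$.
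\begin{enumerate}
\item[(a)] If the center of a sphere is within $1$ of the segment $[o,go]$, then its
distance from the line through $o$ and $go$ differs from the radius by more than
$\delta$.
\item[(b)] No point of $[o,go]$ is within $\delta$ of two spheres, and neither endpoint
is within $\delta$ of a sphere.
\end{enumerate}
Choose the radii in turn. Distinct spheres with the same index $i$ are far apart. The
points of the segments within $\delta$ of a sphere already chosen form $O(\Lambda)$
intervals, each of length $O(\sqrt\delta)$. So (a) and (b) exclude a set of values of
$\epsilon_i$ of measure $O(\Lambda\sqrt\delta)$. This is less than $\epsilon$ when $\delta$ is
a small multiple of $\Lambda^{-2}$, which proves the claim.

Cut $[o,go]$ at its crossings with spheres. Label each crossing by the label of its
sphere, and label the endpoints by $1$ and $g$. Consider a piece whose ends are
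labelled $\gamma$ and $\gamma'$. If it lies in one of the closed balls, it has length at
most $4\epsilon$, and we write down $w(\gamma^{-1}\gamma')$, of weight $\poly(t)$. Otherwise
it misses all the open balls, and so lies in a lifted tube. By the choice of the
$\tilde q_i$, this tube is both $\gamma\widetilde\Theta_j$ and $\gamma'\widetilde\Theta_j$. Thus
$\gamma^{-1}\gamma'=\tau_j^k$ for some $k$, and we write down $\tau_j^k$. Let $W(g)$ be the
concatenation of these words. Property (1) is clear.

For (2), a prefix ending in the word for a piece of the first kind is given a
parameter in that piece. For a piece of the second kind, the points $\gamma\tau_j^io$,
with $i$ between $0$ and $k$, are within $O(t)$ of evenly spaced points of the axis. The
first and last are within $O(t)$ of the ends of the piece. By convexity of the distance
function, they are all within $O(t)$ of evenly spaced points of the piece, and we use the
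parameters of those points. Property (3) follows from (2), since there are $O(1)$
crossings per unit length and $\tau_j^k$ has weight at most $1+2|\tau_j^k|$.

For (4), recall that $d(\alpha_g(s),\alpha_{g'}(s))=O(e^{s-p})$ for $0\le s\le p$. Take
$R=O(t)$ with $e^{-R}$ much smaller than $\delta$. If $p\le R+2$, the empty prefix will
do. Otherwise choose $s_1\in[p-R-1,p-R]$ so that $\alpha_g(s_1)$ is not within $\delta$ of a
sphere. Rotate $\alpha_g$ about $o$ to $\alpha_{g'}$, through the smaller angle. On the
parameter interval $[-1,s_1+1]$ the moving line stays within $\delta/10$ of the original
one. By (a), its part over $[0,s_1]$ is never tangent to a sphere. By (b) and the choice
of $s_1$, its crossings never collide and never reach $0$ or $s_1$. So $\alpha_g$ and
$\alpha_{g'}$ cross the same spheres in the same order up to time $s_1$. The two words
therefore agree up to the last of these crossings. Let $\gamma$ be its label.

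If $\alpha_g(s_1)$ is in a ball, then $\gamma o$ is within $O(t)$ of it and we are done.
Otherwise both geodesics are in the same tube, and the words continue with $\tau_j^k$
and $\tau_j^{k'}$. These have prefixes $\tau_j^i$ and $\tau_j^{i'}$ for which
$\gamma\tau_j^io$ and $\gamma\tau_j^{i'}o$ are within $O(t)$ of $\alpha_g(s_1)$. If $i$ and
$i'$ have the same sign, the shorter of the two extends the common prefix as required.
If not, then $|i|\ell_j\le|i-i'|\ell_j=O(t)$, so $\gamma o$ is already within $O(t)$ of
$\alpha_g(s_1)$.
\end{proof}

If $UV$ is a prefix of $W(g)$, call $s(UV)-s(U)$ the \emph{span} of this occurrence of
$V$. It differs from $|V|$ by at most $2E$. Spans add, so every factor $VV'$ of $W(g)$
has $|VV'|\ge|V|+|V'|-6E$. In terms of matrices,
\begin{equation}\label{eq:nocancel}
\|VV'\|\ge e^{-3E}\,\|V\|\,\|V'\|.
\end{equation}

\begin{lemma}\label{lem:tripod}
If $g_1,g_2,g_3\in\mathcal G$ and $g_1g_2g_3=1$, then there are factorizations
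\[ W(g_i)=P_i\,C_i\,P_{i+1}^{-1}\qquad(i\bmod3), \]
letter for letter, in which each $C_i$ has weight $\poly(t)$. The word $C_1C_2C_3$ is
trivial in $G$.
\end{lemma}

\begin{proof}
Put $p_i=\frac12(|g_i|+|g_{i-1}|-|g_{i+1}|)$, so that $p_i+p_{i+1}=|g_i|$. Take the common
prefix of $W(g_i)$ and $W(g_{i-1})^{-1}$ given by Lemma \ref{lem:code}(4). Remove letters
from its end until it is empty or has displacement at most $p_i-2E$, and call the result
$P_i$. Then $|P_i|\ge p_i-3E$.

In $W(g_i)$, the prefix $P_i$ is empty or ends at a parameter at most $p_i-E$. The suffix
$P_{i+1}^{-1}$ is empty or begins at a parameter at least $p_i+E$. So they do not overlap.
The word $C_i$ between them has span at most $8E$, and Lemma \ref{lem:code}(3) bounds its
weight. Finally, $W(g_1)W(g_2)W(g_3)$ is freely equal to $P_1C_1C_2C_3P_1^{-1}$.
\end{proof}

Write $W_e=W(f(g_e))$, and apply Lemma \ref{lem:tripod} to every triangle of $T$. Each
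$W_e$ receives one factorization for each triangle containing $e$. Cut every middle word
$C_i$ into $\poly(t)$ syllables. The \emph{cuts} of $W_e$ are its two ends, the ends of its
middle words, and the ends of their syllables. There are $\poly(t)$ cuts in all. An
occurrence of a word in $W_e$ \emph{touches} a cut if the cut is inside it or at one of
its ends.

\begin{lemma}\label{lem:cut}
If $V$ is a factor of some $W_e$ and $|V|>10E$, then some occurrence of $V$ or $V^{-1}$, in
some $W_{e'}$, touches a cut.
\end{lemma}

\begin{proof}
Suppose not. Mark every letter of every $W_e$ which belongs to an occurrence of
$V^{\pm1}$. No such occurrence fits inside a syllable, since $|V|>E$. So in each
factorization $P_iC_iP_{i+1}^{-1}$, each occurrence lies wholly in $P_i$ or wholly in
$P_{i+1}^{-1}$. It is matched by an occurrence in the other copy of that word, on the
adjacent side of the triangle. Thus the $C_i$ are unmarked, and the two copies of each
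$P_i$ are marked in the same way.

Let $\bar A$ be a disjoint copy of $A$, and replace each marked letter $a^{\pm1}$ by
$\bar a^{\pm1}$. Around each triangle, the new words multiply to a conjugate of
$C_1C_2C_3$. So they define a homomorphism
\[ \phi\colon\pim\to G*F(\bar A). \]
The retraction $\bar a\mapsto a$ takes $\phi$ to $f$, so $\phi$ is injective. The group $\pim$
is freely indecomposable and not cyclic. By the Kurosh subgroup theorem, $\phi$ is
conjugate to a homomorphism into $G$. Hence any two retractions onto $G$ take $\phi$ to
homomorphisms which are conjugate in $G$. Using $\bar a\mapsto1$, we see that deleting the
marked letters gives a conjugate $f'$ of $f$.

Suppose that $W_e=U_0V_1U_1\cdots V_rU_r$, where the $V_i$ are the maximal marked blocks and
$r\ge1$. Each $V_i$ contains an occurrence of $V^{\pm1}$, so its span exceeds $8E$. Therefore
\[ |f'(g_e)|\le\sum_{i=0}^r|U_i|\le|f(g_e)|-8Er+2E(r+1)<|f(g_e)|. \]
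The words without marks are unchanged. This contradicts the choice of $f$.
\end{proof}

\begin{theorem}\label{th:compress}
The words $W_e$ have straight-line programs of size $\poly(t)$. For each triangle of $T$,
the word $W_{01}W_{12}W_{02}^{-1}$ is freely equal to a product of $\poly(t)$ conjugates of
the $r_\sigma^{\pm1}$, by words which have straight-line programs of size $\poly(t)$.
\end{theorem}

\begin{proof}
For a cut $\kappa$ of $W_e$, let $Y_{\kappa,i}$ be the factor extending $2^i$ letters to
each side of $\kappa$, or to the end of $W_e$ if that comes first. The word $Y_{\kappa,0}$ has
at most two letters. The word $Y_{\kappa,i+1}$ is a concatenation of at most four factors
$V$, each with at most $2^i$ letters. If $|V|\le10E$, then $V$ has weight $\poly(t)$, and so
has a program of that size. Otherwise Lemma \ref{lem:cut} shows that $V$ or $V^{-1}$ is a
factor of some $Y_{\kappa',i}$.

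By Lemma \ref{lem:code}(3), $W_e$ has at most $2^{O(t)}$ letters, so it equals $Y_{\kappa,i}$
for some $i=O(t)$. There are $\poly(t)$ words $Y_{\kappa,i}$ up to this level, and (W2) gives
the first assertion. For the second, apply Lemma \ref{lem:area}(2) to $C_1C_2C_3$ and
conjugate by the prefix $P_1$, using (W2) again.
\end{proof}

\section{Main theorems}\label{sec:main}

Let $T$ triangulate a closed oriented $3$--manifold $M$, which need not be hyperbolic. Let
$n\ge1$ be given in unary, and let $v\in2^{-n}\Z$.

\begin{definition}\label{def:cert}
An \emph{$(n,v)$--certificate} for $T$ consists of a precision $b$ in unary and the
following data.
\begin{enumerate}
\item A model, and a seed for which interval arithmetic verifies (S1)--(S3). These
determine $N$, its group $G$, and a representation $\rho$ of $G$.
\item A straight-line program for a word $W_e$ in $A^{\pm1}$ for each edge of $T$, empty for
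edges of the tree. For each triangle, an expression of $W_{01}W_{12}W_{02}^{-1}$ in $F(A)$ as
a product of conjugates of the $r_\sigma^{\pm1}$, with conjugators given by straight-line
programs. These determine a homomorphism $f\colon\pim\to G$.
\item A nonzero vector in $\Q(i)^2$ for each vertex of $T$ and each interior vertex of
$N_0$. For each $j$, a choice of an eigenvalue $\lambda$ of $\rho(\tau_j)$ and of a column of
$\rho(\tau_j)-\lambda I$, which interval arithmetic shows to be nonzero.
\end{enumerate}
We require that interval arithmetic at precision $b$, starting from the enclosure in
Lemma \ref{lem:newton} and using \eqref{eq:vol}, proves
\begin{equation}\label{eq:accept}
\|\rho(a)-X_a\|\le2^{-n}\ \ (a\in A),\qquad
|\vol(\rho)-v|\le2^{-n},\qquad|\vol(\rho f)-v|\le2^{-n}.
\end{equation}
\end{definition}

The sum \eqref{eq:vol} for $\vol(\rho)$ is taken over the tetrahedra of $N_0$ having no edge in
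$\partial N_0$. To justify this, note that the column chosen in (3) is an eigenvector of
$\rho(\tau_j)$. Extend the triangulation and the tree over the $j$th solid torus, and use this
eigenvector at all vertices of that solid torus. Then every tetrahedron with an edge in the
solid torus contributes zero.

By (W1) and Section \ref{sec:tools}, a certificate can be checked in time polynomial in its
size and that of $T$.

\begin{lemma}\label{lem:complete}
If $M=\Hy/\Gamma$ and $|v-\vol M|\le2^{-n-1}$, then $T$ has an $(n,v)$--certificate of size
$\poly(t,n)$. Its part (1) can be chosen to depend only on $\Gamma$, $t$ and $n$.
\end{lemma}

\begin{proof}
Take the geometric model, the seed of Theorem \ref{th:seed}, and the programs of Theorem
\ref{th:compress} with unused lines removed. The identification $\iota\colon G\to\Gamma$ has
$\vol(\iota)=\vol(\iota f)=\vol M$. We show that for a suitable $b=\poly(t,n)$, the computed
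enclosures for the two volumes lie within $2^{-n-1}$ of these values.

The enclosures for the generators lie within $2^{\poly(t)-b}$ of the $\iota(a)$. Every line of
the program for $W_e$ is a factor of $W_e$. By \eqref{eq:nocancel}, each multiplication
increases the error, relative to the norm of the matrix, by a factor $O(e^{3E})$. There are
$\poly(t)$ multiplications. So $\iota(W_e)$ is obtained with relative error $2^{\poly(t)-b}$,
however large it is. The matrices $\iota(x_e)$ are obtained with error $2^{\poly(t)-b}$, as in
Theorem \ref{th:seed}. The eigenvalues of $\iota(\tau_j)$ differ by at least $2^{-O(t)}$, since
$\ell_j\ge2^{-O(t)}$. So we can choose a column of norm at least $2^{-O(t)}$ in (3), and it too
is computed with error $2^{\poly(t)-b}$.

Choose the other vectors independently and uniformly from the unit sphere. With positive
probability, $|c_e|\ge\|\iota(W_e)\|/\poly(t)$ for every edge $e$ of $T$, and
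$|c_e|\ge2^{-O(t)}$ for every edge of $N_0$ outside the boundary. The second statement uses
that such an edge has an interior endpoint, because $\partial N_0$ is full. Both bounds survive
rounding the vectors to $\poly(t)$ bits. All the cross ratios in \eqref{eq:vol} are then
computed with relative error $2^{\poly(t)-b}$. Since $\mathcal D$ is H\"older continuous, the
lemma follows.
\end{proof}

From now on we consider only certificates within the size bound of Lemma
\ref{lem:complete}, so that their existence is an $\NP$ question.

\begin{lemma}\label{lem:sound}
There is $n_0=O(t)$ with the following property. Suppose that $M$ is hyperbolic, $n\ge n_0$ and
$v\ge\vol M-3\cdot2^{-n}$. Then, for any $(n,v)$--certificate, $\rho f$ induces an isomorphism
from $\pim$ onto the image $\Gamma_\rho$ of $\rho(G)$ in $PSL_2\C$. This group is discrete, and
$\Hy/\Gamma_\rho\cong M$.
\end{lemma}

\begin{proof}
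Volumes of closed hyperbolic $3$--manifolds have a universal positive lower bound. Using this
and Lemma \ref{lem:size}, choose $n_0$ so that $4\cdot2^{-n_0}$ is less than both
$\frac12\vol M$ and $c\min(1,\sys M)$. By \eqref{eq:accept}, we have
$\vol(\rho)>\frac12\vol M$, and Theorem \ref{th:gap} applies to $\rho f$. It remains to show that
$\rho f$ and $\rho$ have the same image in $PSL_2\C$.

The map $f$ is injective, since $\rho f$ is. By the Kurosh subgroup theorem there is a
decomposition $N=N_1\#N_2$, with $N_1$ prime, and a corresponding splitting $G=G_1*G_2$ with
$f(\pim)\subset G_1$. We have
\[ Z^1(G,\Ad\rho)=Z^1(G_1,\Ad\rho)\oplus Z^1(G_2,\Ad\rho). \]
The group $\rho(G_1)$ contains a lattice, so its coboundaries already have dimension $3$. By
Lemma \ref{lem:newton}, $G_2$ has no nonzero coboundaries. Hence $\rho(G_2)\subset\{\pm I\}$, and
$\vol(\rho)=\vol(\rho|_{G_1})$.

The prime manifold $N_1$ has infinite noncyclic fundamental group, so it is aspherical. Its
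cover corresponding to $f(\pim)$ is homotopy equivalent to $M$. This cover is therefore closed,
of some finite degree $d$. Thus $\vol M=\vol(\rho f)=\pm d\vol(\rho)$. Since
$\vol(\rho)>\frac12\vol M$, we get $d=1$ and $f(\pim)=G_1$.
\end{proof}

\begin{theorem}\label{th:np}
Some language in $\NP$ contains every triangulation of a closed hyperbolic $3$--manifold, and no
triangulation of a closed $3$--manifold with zero simplicial volume.
\end{theorem}

\begin{proof}
Fix $n$ so that every closed hyperbolic $3$--manifold has volume greater than $2^{1-n}$. Take the
triangulations which have an $(n,v)$--certificate with $v>2^{-n}$. By Lemma \ref{lem:complete},
these include all triangulations of closed hyperbolic manifolds. By \eqref{eq:accept}, each of them
has a representation of nonzero volume, and hence has nonzero simplicial volume.
\end{proof}

\begin{theorem}\label{th:main}
There is an oracle algorithm which, given a triangulated closed $3$--manifold $M$ and an integer
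$n$ in unary, decides whether or not $M$ is hyperbolic, and if so describes the hyperbolic
structure to precision $n$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:normal} we may assume that $M$ is irreducible and atoroidal. By Theorem
\ref{th:geom}, it is then hyperbolic exactly when its triangulation belongs to the language of
Theorem \ref{th:np}.

Suppose that it is hyperbolic, and increase $n$ to $n_0$ if necessary. By binary search, find the
largest $v\in2^{-n}\Z$ for which there is an $(n,v)$--certificate. Lemma \ref{lem:complete} bounds
$v$ from below, and \eqref{eq:accept} and Theorem \ref{th:gap} bound it from above. Together they
give
\begin{equation}\label{eq:v}
|v-\vol M|\le2^{-n}.
\end{equation}
Find such a certificate, as in Remark \ref{rem:oracle}. Output $v$, the matrices $X_a$ and the
programs for the $W_e$. By Lemma \ref{lem:sound} and \eqref{eq:accept}, these describe the
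hyperbolic structure to precision $n$.
\end{proof}

\begin{theorem}\label{th:homeo}
There is an oracle algorithm which, given two triangulated closed $3$--manifolds, at least one of
them hyperbolic, decides whether or not they are homeomorphic.
\end{theorem}

\begin{proof}
Call them $M$ and $M'$, and let $t$ bound the sizes of both triangulations. By Theorem
\ref{th:main} we may assume that both are hyperbolic, and that we know numbers $v$ and $v'$
satisfying \eqref{eq:v} for $M$ and $M'$, with $n=n_0$. Ask the oracle whether there are
orientations of $M$ and $M'$, a number
\[ v''\ge\max(v,v')-2\cdot2^{-n}, \]
and $(n,v'')$--certificates for the two triangulations which have the same part (1).

If $M\cong M'$, then for suitable orientations both are $\Hy/\Gamma$, with the same $\Gamma$. Lemma
\ref{lem:complete} supplies the certificates, with $v''$ a multiple of $2^{-n}$ nearest to the
common volume. Conversely, suppose that the certificates exist. By \eqref{eq:v}, Lemma
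\ref{lem:sound} applies to both. They have the same representation $\rho$, so
$M\cong\Hy/\Gamma_\rho\cong M'$.
\end{proof}

\end{document}
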